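\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\def\S{\mathbb{S}}
\def\R{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{mythm}{Theorem}
\renewcommand{\themythm}{\Alph{mythm}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Density of ancient solutions of the MCF]{On the density of ancient mean curvature flows in the sphere and in Euclidean space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\parindent=0mm
\parskip=3mm

\begin{abstract}
We prove that every closed immersed curve in $\S^2$ or $\R^2$, and every closed rotational hypersurface in $\S^{n+1}$ or $\R^{n+1}$, is a smooth limit of time slices of smooth compact ancient solutions of the mean curvature flow. The solutions can be taken embedded for an open class of data whose closure contains all the convex ones, and their area can grow arbitrarily fast backwards in time. As a consequence, we obtain embedded eternal solutions in $\S^2$ converging to a great circle, and eternal flows of embedded Hopf tori in $\S^3$ converging to a Clifford torus. In particular, the known classifications of compact ancient solutions have no analogue under the sole assumption of embeddedness.
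\end{abstract}

\maketitle

\section{Introduction}

Let $N$ be the unit sphere $\S^{n+1}$ or the Euclidean space $\R^{n+1}$, and let $M$ be a closed connected $n$-manifold. A smooth family of immersions $f_t:M\to N$ moves by {\em mean curvature flow} (MCF) if its velocity is the mean curvature vector,
\begin{equation}\label{MCF}
\partial_tf_t=\mathbf{H}_{f_t}.
\end{equation}
For $n=1$ this is the curve shortening flow. A solution is {\em ancient} if it is defined for all sufficiently negative times, and {\em eternal} if it is defined for all times.

Since \eqref{MCF} is ill posed backwards, ancient solutions are usually regarded as rare, and a central problem is to classify them. The simplest eternal solutions in the sphere are those moving along a Killing field. Magliaro, Mari, Roing \& Savas-Halilaj \cite{mmrs}, who studied such solitons for the Hopf field, observed that the compact ones are minimal. For general compact ancient solutions, the picture is the following.
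\begin{enumerate}
\item[(a)] Convex solutions in the sphere are equators or shrinking caps; see Bryan \& Louie \cite{bl} for $n=1$, and Huisken \& Sinestrari \cite{hs} and Bryan, Ivaki \& Scheuer \cite{bis} for $n\ge2$. In the plane they are circles or Angenent ovals, by Daskalopoulos, Hamilton \& \v{S}e\v{s}um \cite{dhs}.
\item[(b)] Bounds on the area also give rigidity. Choi \& Mantoulidis \cite{cm} classified the solutions of small area in the sphere. Choi, Seo, Su \& Zhao \cite{cssz} proved that embedded planar solutions of finite entropy are convex. For length bounds and rigidity on some warped products, see Goh \& Lee \cite{gl}.
\item[(c)] Non-convex examples have been constructed one family at a time. They include the flows out of unstable minimal submanifolds \cite{cm}, the ancient tori of Bourni, Langford \& Mramor \cite{blm}, the immersed curves of Angenent \& You \cite{ay}, and the embedded planar spiral of Charyyev \cite{cha} and Zhang, Olson, Khan \& Angenent \cite{zoka}. Eternal weak solutions between a Clifford torus and an equator were found by Chen \& Gaspar; see \cite{chen}.
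\end{enumerate}

We show that, without convexity or an area bound, ancient solutions are in fact dense. For $n\ge2$, we call a closed immersed hypersurface {\em rotational} if it is obtained by letting $O(n)$ act on a profile curve. The profile is either a closed curve that misses the axis, or an arc whose two ends lie on the axis. For $n=1$ no symmetry is required: we agree that {\em every} closed immersed curve is rotational, and is its own profile.

\begin{mythm}\label{THMA}
Let $n\ge1$, $\tau\ge0$, and let $f_t:M\to N$, $t\in[0,\tau]$, be a smooth MCF of closed rotational hypersurfaces. Then there are smooth ancient solutions $f^j_t:M\to N$, $t\in(-\infty,\tau]$, with the following properties:
\begin{enumerate}
\item[(a)] $f^j\to f$ in $C^\infty(M\times[0,\tau])$;
\item[(b)] $\operatorname{Area}(f^j_t)\ge\Lambda(t)$ for all $t\le-1$, where $\Lambda$ is any continuous function prescribed in advance.
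\end{enumerate}
In particular, the time slices of compact ancient solutions are dense in the space of all closed immersed curves of $\S^2$ and of $\R^2$.
\end{mythm}

Thus, an inequality that is preserved under smooth limits and holds on all ancient curve shortening flows must hold on every flow.

We next consider embedded solutions. Let $z$ be the radius of the $O(n)$-orbits if $n\ge2$, and a linear height function of our choice if $n=1$. An embedded rotational hypersurface is called {\em simple} if $z$ is a Morse function on its profile with the least possible number of critical points: two on a closed curve, and one on an arc.

\begin{mythm}\label{THMB}
If $f_0$ is simple, or is a smooth limit of simple hypersurfaces, then the solutions in Theorem \ref{THMA} can be chosen embedded for all times.
\end{mythm}

\begin{remark}\label{rem}
Being simple is a $C^2$-open condition. On a closed curve, the mean number of critical points of the height functions is $1/\pi$ times its total curvature as a curve of $\R^3$; see \cite{milnor}. Hence every embedded curve of $\S^2$ or $\R^2$ with total curvature less than $4\pi$ is simple. This includes all convex curves and all curves $C^2$-close to a great circle. For $n\ge2$, strictly convex rotational spheres are simple, because $z$ has only non-degenerate maxima on their profiles.
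\end{remark}

The theorem of Bryan \& Louie is sometimes quoted for all embedded curves, as in \cite{mmrs}. Theorem \ref{THMB} shows that its convexity assumption is essential. It also shows that embedded ancient solutions in a sphere obey no area bound of any kind. The same construction gives eternal solutions. Recall that a {\em Hopf torus} is the preimage of a closed curve under the Hopf fibration $\S^3\to\S^2$.

\begin{mythm}\label{THMC}
Every simple curve that bisects the area of $\S^2$ is a smooth limit of time slices of embedded eternal solutions. These converge to great circles as $t\to+\infty$, and their length can be made to diverge arbitrarily fast as $t\to-\infty$.

Their Hopf tori give smooth embedded eternal solutions in $\S^3$ converging to Clifford tori. The slices of these solutions are dense among the Hopf tori that are $C^2$-close to a Clifford torus and bisect the volume of $\S^3$.
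\end{mythm}

The main step is to show that the flow has dense range over a time interval of fixed length $T$. We shear a given profile along a Killing field by a very high and very fine saw-tooth. The teeth retract like grim reapers, and until they disappear at time $T$ they keep the underlying shape frozen. Only the folds of the profile move. Each of them consumes area at a known rate, and we supply it beforehand with the exact amount that it will consume.

To recover the shape after time $T$ we use the primitive of a graph and Harnack-type quantities built from it. These tools, and the principle that regularity sets in after a delay measured by an area, are due to Sobnack \& Topping \cite{st}; see also Neves \cite{neves}. The analogous density problem for the Navier--Stokes equations was raised by Bardos \& Tartar \cite{bt}; see \cite{cfkm}. Our method does not decide whether Theorem \ref{THMB} holds for all embedded curves, nor whether Theorem \ref{THMA} holds without symmetry when $n\ge2$.

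\section{Rotational flows}

In this section we write the flow as a conservation law and prove four lemmas about it.

\subsection{Derivation of the equation}
For $p\in\S^{n-1}$, write the points of $\S^{n+1}$ as $(zp;\sqrt{1-z^2}\,e^{i\theta})$ and those of $\R^{n+1}$ as $(zp;\theta)$. If $n\ge2$, the axis is $\{z=0\}$. If $n=1$, we take $p=1$, we let $z$ have either sign, and there is no axis. On the sphere we work in $\{|z|<1\}$ and lift arcs so that $\theta\in\R$. The metric of the $(\theta,z)$-plane is $w\,d\theta^2+w^{-1}dz^2$, and we set
\[
w=1-z^2,\quad \beta=nz-\frac{n-1}{z}\quad\text{on }\S^{n+1},\qquad\quad
w=1,\quad \beta=-\frac{n-1}{z}\quad\text{on }\R^{n+1}.
\]
Up to reparametrization, \eqref{MCF} says that the profile moves with velocity $\kappa\nu+Y$, where $\kappa\nu$ is its curvature vector and $Y=-(n-1)\nabla\log z$. Since $\nabla^2z$ is $w'/2$ times the metric, along the profile we have
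\begin{equation}\label{zeq}
z_t=z_{ss}+\beta(z),
\end{equation}
where $s$ is the arc-length. In particular the lines $z=Z(\zeta,t)$, where
\[
Z_t=\beta(Z),\qquad Z(\zeta,0)=\zeta,
\]
are solutions. We call them {\em leaves}, and we use $(\zeta,t)$ as coordinates. A {\em rectangle} is a compact rectangle in these coordinates, whose leaves stay away from the axis and from $\{w=0\}$. We write $dz=Z_\zeta\,d\zeta$, and we denote by $D=\partial_t+\beta\partial_z$ the time derivative at fixed $\zeta$.

For a graph $\theta=u(z,t)$, define the angle
\[
\vp=\arctan(wu_z)\in(-\pi/2,\pi/2).
\]
Then $\kappa\,ds=d\vp+\frac12w'd\theta$, and the flow becomes
\begin{equation}\label{eq}
Du=\vp_z.
\end{equation}
In integrated form,
\begin{equation}\label{law}
\frac{d}{dt}\int_{\zeta_1}^{\zeta_2}u\,dz=\vp(\zeta_2,t)-\vp(\zeta_1,t)+\int_{\zeta_1}^{\zeta_2}\beta'u\,dz.
\end{equation}

If $z$ is a Morse function on the profile, we call its critical points {\em folds}. They divide the profile into graphs, called {\em branches}. We always describe a fold as a maximum. Minima are treated in the same way, after the change $(\theta,z)\mapsto(-\theta,-z)$. Two branches $u_-<u_+$ meet at a fold, and there $\vp_-\to\pi/2$ and $\vp_+\to-\pi/2$. By \eqref{zeq}, the $\zeta$-coordinate $\xi(t)$ of the fold has negative derivative.

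\subsection{Primitives}
On a rectangle, fix a base point $\zeta_0$ and put
\[
\cK U=\beta'U-\int_{\zeta_0}^{\zeta}\beta''U\,dz.
\]
Thus $|\cK U|\le C\sup_\zeta|U|$ and $(\cK U)_z=\beta'U_z$. Let $(u,\vp)$ be any pair satisfying \eqref{law}, with $\vp$ continuous. We call {\em primitive} of the pair a function $U$ such that
\begin{equation}\label{prim}
U_z=u,\qquad DU=\vp+\cK U.
\end{equation}
The primitives are the functions $U=\int_{\zeta_0}^\zeta u\,dz+c(t)$, where $c'=\vp+\beta'c$ along the leaf $\zeta_0$. The initial value of $c$ is arbitrary. Since $|\vp|\le\pi/2$, primitives move with bounded speed, however wild $u$ may be.

To a solution $u$ of \eqref{eq} we associate the operator
\[
\cL=D-w\cos^2\vp\;\partial_z^2.
\]

\begin{lemma}\label{formulas}
Let $u,\bar u$ solve \eqref{eq}, with primitives $U,\bar U$. Then the following formulas hold:
\begin{enumerate}
\item[(a)] $\cL\vp=\gamma\sin\vp\cos\vp$, where $\gamma=\beta w'/w-\beta'$. The function $\gamma$ is bounded on rectangles, and bounded above near the axis.
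\item[(b)] $\cL U=\vp-\sin\vp\cos\vp+\cK U$.
\item[(c)] The difference $V=U-\bar U$ satisfies
\[
\cL V=\vp-\bar\vp-\cos^2\vp\,(\tan\vp-\tan\bar\vp)+\cK V.
\]
\item[(d)] At a fold, the area $A(\zeta,t)=\int_\zeta^{\xi(t)}(u_+-u_-)\,dz$ satisfies
\[
DA=-\pi+\vp_--\vp_++\int_\zeta^{\xi(t)}\beta'(u_+-u_-)\,dz.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Differentiating \eqref{eq} gives $Du_z=\vp_{zz}-\beta'u_z$. Hence $D\vp=\cos^2\vp\,(w\vp_{zz}+\gamma\tan\vp)$. Near the axis, $\beta w'$ is bounded and $\beta'>0$. This proves (a). Items (b) and (c) follow from \eqref{prim} and $wU_{zz}=\tan\vp$. For (d), integrate \eqref{eq} up to the fold, where $u_+-u_-=0$ and $\vp_+-\vp_-=-\pi$.
\end{proof}

\subsection{Regularity of graphs}
When $\vp$ stays away from $\pm\pi/2$, the equation of the graph is uniformly parabolic, and standard interior estimates bound all derivatives. This also holds near the axis, where $u$ is viewed as a radial function of $n$ variables. The next lemma is a version of the interior gradient estimate of Ecker \& Huisken \cite{eh}.

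\begin{lemma}\label{grad}
Let $u$ be a smooth solution for $t\in[t_1,t_2)$ on a region bounded by two leaves, or by a leaf and the axis. Let $\chi\le1$ be a smooth function which is non-positive on the bounding leaves and satisfies $D\chi=0$ and $w\chi_{zz}\ge-K$, with $K\ge0$. If $\cos\vp\ge c\chi$ at time $t_1$ for some $c\in(0,1]$, then
\[
\cos\vp\ge c\,e^{-(C+K)(t-t_1)}\chi,\qquad\text{where }C=1+\sup\max\{\gamma,0\}.
\]
In particular, away from the bounding leaves, $u$ extends smoothly to $t=t_2$.
\end{lemma}

\begin{proof}
By Lemma \ref{formulas}(a), $\cL\cos\vp\ge-(C-1)\cos\vp$. Call $B$ the claimed lower bound, with $c$ slightly decreased. A first point where $\cos\vp=B$ cannot lie on a bounding leaf, nor on the axis, where $\vp=0$. At such a point,
\[
\cL B\le-(C+K)\cos\vp+K\cos^2\vp\le-C\cos\vp<\cL\cos\vp,
\]
which contradicts the maximum principle.
\end{proof}

Closeness of primitives implies smooth closeness after an arbitrarily short delay. This is a local form of the phenomenon studied in \cite{st}.

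\begin{lemma}\label{delay}
Let $u^j$ and $\bar u$ be smooth solutions on a rectangle $J\times[0,t_1]$. Assume that $V^j=U^j-\bar U$ tends to zero uniformly at $t=0$. Let $J'$ be a compact interval in the interior of $J$.
\begin{enumerate}
\item[(a)] For every small $h>0$, and $j$ large depending on $h$, we have $|\vp^j(\cdot,h)|\le\vp_1$ on $J'$. Here $\vp_1<\pi/2$ depends only on $\sup|\bar\vp|$.
\item[(b)] A subsequence of $u^j$ converges in $C^\infty_{\rm loc}(J'\times(0,t_1])$ to a solution that is smooth up to $t=0$, with initial value $\bar u(\cdot,0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We drop the index $j$, and take it so large that $|V(\cdot,0)|\le h^2$. By \eqref{prim}, $|V|\le Ch$ for $t\le h$. Let $2\rho$ be the distance from $J'$ to $\partial J$, and let $\zeta_1$ be within distance $\rho$ of $J'$. For $t\le h$, compare $\pm V$ with
\[
2h^2+K_1h(\zeta-\zeta_1)^2+K_2ht.
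\]
For $K_1$ large there is no contact on $\partial J$. At an interior contact point we have $\pm V_{zz}\le CK_1h$, hence $\pm DV\le CK_1h+Ch$. For $K_2$ large this is impossible at a first contact. Therefore $|V(\zeta_1,t)|\le Ch^2$ for $t\le h$.

Now let $\zeta_1\in J'$ and consider, for $|\zeta-\zeta_1|\le\rho$ and $0\le t\le h$, the function
\[
\Phi=\vp-h^{-3/2}V-4(1-t/h)-4(\zeta-\zeta_1)^2/\rho^2.
\]
For small $h$ its maximum is not on the parabolic boundary. At the maximum, therefore,
\[
0\le\cL\Phi\le Ch^{-1}-h^{-3/2}\cL V,
\]
and so $\cL V\le C\sqrt h$. By Lemma \ref{formulas}(c), $\cL V-\cK V$ tends to $\pi/2-\bar\vp>0$ as $\vp\to\pi/2$. Hence $\vp\le\vp_0$ at the maximum, where $\vp_0<\pi/2$ depends only on $\sup|\bar\vp|$. It follows that $\vp(\zeta_1,h)\le\vp_0+C\sqrt h$. The lower bound is symmetric, and (a) is proved.

Apply (a) on a slightly larger interval, and then Lemma \ref{grad}. For large $j$, this bounds $u^j_z$ for $t\ge h$, by a constant independent of $h$. Since the primitives are bounded, so is $u^j$. A subsequence thus converges smoothly for $t>0$ to a solution with bounded gradient. Its primitive tends to $\bar U(\cdot,0)$ as $t\to0$, so the limit attains the value $\bar u(\cdot,0)$ uniformly. As this value is smooth, parabolic regularity gives (b).
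\end{proof}

\subsection{Order of the branches and regularity of the folds}
Two branches of an immersed curve may cross. The following lemma keeps the crossings away from the folds.

\begin{lemma}\label{order}
Consider a rectangle $[\ell-2r,\ell+2r]\times[0,2T]$, a smooth function $g=g(\zeta)>0$, and a function $G^0$ with $G^0_z=g$ and $DG^0=\cK G^0$. There is $\eta>0$, depending only on $g$ and the rectangle, with the following property. Let $u,\tilde u$ solve \eqref{eq} there for $t\le t_1\le2T$, and put $G=\tilde U-U$. If $\tilde u-u=g$ at $t=0$ and $|G-G^0|\le\eta$, then $\tilde u>u$ on $\{\ell\}\times[0,t_1]$.
\end{lemma}

\begin{proof}
Put $\delta=r/(4T)$ and
\[
\alpha(t)=G^0(\ell-r+\delta t,t),\qquad\omega(t)=G^0(\ell+r-\delta t,t).
\]
Consider the Lipschitz function
\[
F(t)=\max_{\zeta_1\le\zeta_2}\Big(\min\{G(\zeta_1,t),\omega(t)\}-\max\{G(\zeta_2,t),\alpha(t)\}\Big).
\]
We have $F(0)\le0$. We claim that $F'\le CF$ almost everywhere on $\{F>0\}$.

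Suppose that $F(t)>0$. Among the maximizing pairs, choose one for which $G(\zeta_1)-G(\zeta_2)$ is largest. Since $G^0_\zeta\ge c>0$, we have $0<\zeta_2-\zeta_1\le C\eta$, and both points are within $C\eta$ of $[\ell-r,\ell+r]$. Moreover, $\zeta_1$ maximizes $G$ on $\{\zeta\le\zeta_2\}$, and $\zeta_2$ minimizes $G$ on $\{\zeta\ge\zeta_1\}$. From \eqref{prim} we get
\[
DG(\zeta_1)\le\cK G(\zeta_1),\qquad DG(\zeta_2)\ge\cK G(\zeta_2).
\]
On $[\zeta_1,\zeta_2]$ the function $G$ lies between its end values. Integrating $(\cK G)_z=\beta'G_z$ by parts, we obtain
\[
\cK G(\zeta_1)-\cK G(\zeta_2)\le C\big(G(\zeta_1)-G(\zeta_2)\big)\le C\eta.
\]
For small $\eta$, the value $F(t)$ equals one of the differences
\[
G(\zeta_1)-G(\zeta_2),\qquad\omega-G(\zeta_2),\qquad G(\zeta_1)-\alpha,
\]
and $F'(t)$ is at most the largest derivative among those that equal it. In the first case the derivative is at most $CF$. In the second case $G(\zeta_1)\ge\omega>G(\zeta_2)$, so $\zeta_1$ is within $C\eta$ of $\ell+r-\delta t$. Then $\omega'\le\cK G(\zeta_1)+C\eta-c\delta$, and the derivative is negative for small $\eta$. The third case is symmetric. This proves the claim.

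Hence $F\le0$. This means that $G$ is non-decreasing where $\alpha<G<\omega$, and in particular for $|\zeta-\ell|\le r/4$. There $\tilde u\ge u$, and the strong maximum principle concludes the proof.
\end{proof}

An embedded fold cannot become singular. We prove this with the distance comparison argument of Huisken \cite{hui98}.

\begin{lemma}\label{fold}
For $t\in[0,t_1)$, let an arc of the profile consist of two branches $u_-<u_+$ on $[\ell,\xi(t))$, joined at a non-degenerate fold, with $\inf\xi>\ell$. Assume that $[\ell,\xi(0)]\times[0,t_1]$ is a rectangle, that $u_\pm$ extend smoothly to $t=t_1$ near $\zeta=\ell$, and that $u_-(\ell,t_1)<u_+(\ell,t_1)$. Then the arc extends smoothly to $t=t_1$, and $z$ still has a single, non-degenerate critical point on it.
\end{lemma}

\begin{proof}
For two points $p,q$ of the arc, let $d$ be their distance in the $(\theta,z)$-plane, and let $l$ be the length of the arc between them. We have $l_t\le Cl$, and the total length is bounded. By the assumptions, $d/l$ has a positive lower bound when one of the points lies on the leaf $\ell$.

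Suppose that $d/l$ has a small interior minimum $\mu$, so that $d$ is small. The first variation shows that the unit tangents at $p$ and $q$ both have component $\mu$ along the geodesic $pq$. Thus their normal components agree up to sign. Move $q$ along the arc with speed $1$, and $p$ with speed $\pm1$, so that the normal components of the two velocities agree. Then $l''=0$, and the second variation formula gives
\[
0\le d''\le Cd+\big\langle\nabla d,(\kappa\nu(p),\kappa\nu(q))\big\rangle.
\]
Since $Y$ is Lipschitz, it follows that $(d/l)_t\ge-C\,d/l$. Therefore $d/l\ge c>0$ up to time $t_1$.

Rescale about any point reached by the arc at time $t_1$ above the leaf $\ell$. By the monotonicity formula \cite{hui90}, a sequence of time slices converges in $C^1_{\rm loc}$ to a complete self-shrinking curve of the plane. Because $d/l\ge c$, the limit is a single unbounded curve of multiplicity one. All self-shrinking curves other than lines through the origin are bounded \cite{al}. Hence the Gaussian density is one, and by White's local regularity theorem \cite{white} the curvature stays bounded.

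Finally, by \eqref{zeq}, $z_s$ solves a linear parabolic equation, and it has opposite signs at the two ends of the arc. By \cite{ang}, its number of zeros does not increase, and drops at a multiple zero. So it always has exactly one zero, which is simple.
\end{proof}

\section{Construction of approximate preimages}

Fix an interval $(b_-,b_+)$ as follows. On the sphere, and for the lower end in $\R^{n+1}$ with $n\ge2$, we take interior values of $z$ such that
\begin{equation}\label{band}
\beta(b_-)\le-3/4,\qquad\beta(b_+)\ge3/4.
\end{equation}
The remaining ends are taken infinite. Since $\beta(\pm1)=\pm1$ on the sphere and $\beta\to-\infty$ at the axis, the interval can be made to contain any finite set of interior values. Next, fix $T\in(0,1/2]$ so small that the leaves starting in its closure reach neither the axis nor $\{w=0\}$ for $t\le2T$.

Let $\cC$ be the class of profiles that avoid $\{w=0\}$, and on which $z$ is a Morse function with critical values in $(b_-,b_+)$. The aim of this section is the following result. The essential point is that $T$ does not depend on the profile.

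\begin{proposition}\label{step}
For every $\Gamma\in\cC$ there are profiles $\Gamma'_j\in\cC$ and times $T_j\in[T,2T]$ such that the flow of $\Gamma'_j$ is smooth on $[0,T_j]$, and its slice at time $T_j$ converges smoothly to $\Gamma$. The areas of the hypersurfaces generated by $\Gamma'_j$ tend to infinity. If $\Gamma$ is simple, so is $\Gamma'_j$. If, moreover, $N=\S^2$ and $\Gamma$ bisects the area, so does $\Gamma'_j$.
\end{proposition}

\subsection{The initial curve}\label{initial}
We place $\Gamma$ at time $T$, and we write its branches $\bar u$ as functions of $\zeta$. By \eqref{band}, the $\zeta$-coordinates of its folds lie in $(b_-,b_+)$. Let $e$ denote the coordinate of a typical fold. Choose $r>0$ so small that each branch spans a $\zeta$-interval longer than $14r$ and, at each fold:
\begin{enumerate}
\item[(i)] $[e-6r,e+6r]\subset(b_-,b_+)$;
\item[(ii)] the arc $\{\zeta\ge e-6r\}$ around the fold is a graph over $\theta$ with $z_{\theta\theta}<0$, and on it $\bar u_+-\bar u_-<\pi$.
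\end{enumerate}
Put $\ell=e-3r$. The initial curve depends on a number $\eps\in(0,r/8)$ and on a large integer $k$. We build it in two steps.

{\em Reservoirs.} We keep $u^0=\bar u$ on each branch, except within $\eps$ of the folds. At a fold, we continue the two branches from $\zeta\le e-\eps$ to all larger $\zeta$ as smooth functions $u^0_-<u^0_+$. We require that they stay within $\pi$ of the $\theta$-coordinate of the fold, and that $g=u^0_+-u^0_-$ satisfy
\[
\bar u_+-\bar u_-\le g\le5\pi/3\quad\text{on }[e-\eps,e],\qquad g=5\pi/3\quad\text{for }\zeta\ge e.
\]
Define $e_*\in(e-\eps,e)$ by $\int_{e-\eps}^{e_*}g\,d\zeta=\int_{e-\eps}^e(\bar u_+-\bar u_-)\,d\zeta$, and solve backwards
\begin{equation}\label{ode}
g(\xi)\,Z_\zeta(\xi,t)\,\xi'=-\pi,\qquad\xi(T)=e_*.
\end{equation}
The height $Z(\xi(t),t)$ has derivative $\beta-\pi/g$, and it is less than $b_+$ at time $T$. If it were equal to $b_+$ at an earlier time, then $\xi>e$ at that time, and the derivative would be at least $3/4-3/5>0$. Hence the height stays below $b_+$. If $b_+=\infty$, then $Z_\zeta\ge1$ and $\xi'$ is bounded. In both cases $\xi$ is defined on $[0,T]$, and $\xi(0)<b_+$.

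We join $u^0_-$ to $u^0_+$ by a non-degenerate fold at $\zeta=\xi(0)$. In doing so we modify them only on $[\xi(0)-1/k,\xi(0)]$, keeping their difference in $(0,2\pi)$ and its integral unchanged. A branch that ends on the axis is continued smoothly over the leaves that collapse before time $T$, so as to be constant near $\zeta=0$.

{\em Shear.} Let $\psi_k(\zeta)=\arcsin(\sin k\zeta)$. This is a triangular wave with slopes $\pm k$ and extreme values $\pm\pi/2$. On the leaves that survive until time $T$, put
\[
m(\zeta,t)=\int_t^T\frac{dt'}{Z_\zeta(\zeta,t')}.
\]
Choose smooth functions $\sigma_k(\zeta)$, vanishing near the axis, such that
\[
\|\sigma_k+\psi_k'\,m(\cdot,0)\|_{L^1(J)}\le1/k
\]
for each compact interval $J$ of such leaves and all large $k$. We apply the diffeomorphism $(\theta,\zeta)\mapsto(\theta+\sigma_k(\zeta),\zeta)$ to the curve just constructed. The result, placed at time $0$, is a profile $\Gamma^{\eps,k}\in\cC$. The total variation of $\sigma_k$ diverges on every interval $J$, so the area tends to infinity with $k$.

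If $\Gamma$ is simple, each leaf meets the unsheared curve at most twice. The two points are distinct away from the folds, also modulo $2\pi$ on the sphere, provided that the continuations towards the axis are chosen disjoint. Hence $\Gamma^{\eps,k}$ is simple.

\subsection{The flow up to time \texorpdfstring{$T$}{T}}
We fix $\eps$ and let $k\to\infty$. We denote by $u$ a branch of the flow of $\Gamma^{\eps,k}$, and by $\xi_k(t)$ the coordinate of a fold. The pair
\[
p=u^0-\psi_k'\,m,\qquad\psi_k
\]
satisfies \eqref{law}, and $p(\cdot,T)=u^0$. Let $P$ be a primitive of this pair and put $V=U-P$, normalized by $V(\zeta_0,0)=0$. Then
\begin{equation}\label{DV}
DV=\vp-\psi_k+\cK V.
\end{equation}

{\bf Fact 1:} {\em Let $J$ be a fixed compact interval of leaves surviving until time $T$. Suppose that $u$ exists on $J\times[0,t_1]$, where $t_1\le T$, and that $u(\cdot,0)=u^0+\sigma_k$ on $J$. Then $|V|\le Ck^{-1/2}$ at distance at least $2\pi/k$ from $\partial J$, with $C$ independent of $k$ and $t_1$.}

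{\em Proof:} We have $|V(\cdot,0)|\le1/k$, and so $|V|\le C$ by \eqref{DV}. Let $J_+$ be the interval between the first and the last maximum point of $\psi_k$ in $J$. Between consecutive maximum points $a<a'$, define
\[
q_+=k^{3/2}(\zeta-a)(a'-\zeta),
\]
so that $0\le q_+\le\pi^2k^{-1/2}$. Define $J_-$ and $q_-$ in the same way from the minimum points.

For $t<T$, consider a maximum point of $V-q_+$ on $J_+$. We claim that there
\begin{equation}\label{pin}
\vp-\psi_k\le Ck^{-3/2}.
\end{equation}
At a maximum point of $\psi_k$, and in particular on $\partial J_+$, this is clear because $\vp<\pi/2$. At a minimum point of $\psi_k$, the derivative $V_z=u-p$ jumps upwards while $q_+$ is smooth, so $V-q_+$ has no local maximum there. At any other point, $p_z=O(k)$ and
\[
u_z\le p_z+(q_+)_{zz}\le-ck^{3/2}.
\]
Thus $\vp\le-\pi/2+Ck^{-3/2}$, and \eqref{pin} follows. In the same way, $\psi_k-\vp\le Ck^{-3/2}$ at a maximum point of $-V-q_-$ on $J_-$.

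Let $E(t)$ be the largest of these two maxima and $0$. On $J_+\cap J_-$ we have $|V|\le E+Ck^{-1/2}$, and the rest of $J$ has length $O(1/k)$. Hence $|\cK V|\le C(E+k^{-1/2})$ at a point where $E>0$ is attained. By \eqref{DV} and \eqref{pin}, $E'\le C(E+k^{-1/2})$ almost everywhere. Gronwall's lemma concludes the proof.\hfill$\circledast$

{\bf Fact 2:} {\em There is $t_0\in(0,T]$, independent of $\eps$, with the following property. For large $k$, the flow of $\Gamma^{\eps,k}$ is smooth on $[0,T+t_0]$, and its folds stay non-degenerate and constant in number. At each of them
\begin{equation}\label{good}
\xi_k>e-r/4,\qquad0<u_+-u_-<2\pi\quad\text{on }[\ell,\xi_k).
\end{equation}
Moreover, $\xi_k(t)\to\xi(t)$ for each $t<T$.}

{\em Proof:} Let $t_k\le T+t_0$ be the supremum of the times up to which the flow is smooth, the folds are non-degenerate, and $\xi_k>e-r/2$ at each fold. By Lemma \ref{grad}, the flow is smooth up to $t_k$ outside the arcs $\{\zeta\ge e-r/2\}$.

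On $[e-5r,e-r]\times[0,t_k]$, Fact 1 and \eqref{DV} give $|V_\pm|\le Ck^{-1/2}+Ct_0$. On this interval $g$ does not depend on $\eps$. If $t_0$ is small and $k$ is large, Lemma \ref{order} therefore applies to the pairs $(u_-,u_+)$ and $(u_+,u_-+2\pi)$. It gives $0<u_+-u_-<2\pi$ on the leaf $\ell$, up to time $t_k$. By the maximum principle, the same holds on $[\ell,\xi_k)$ for $t<t_k$.

Let $A_k(\zeta,t)$, for $\zeta\ge\ell$, be the area in Lemma \ref{formulas}(d), with $A_k=0$ when $\zeta\ge\xi_k$. That lemma shows that
\begin{equation}\label{lip}
|DA_k|\le C_1,
\end{equation}
with $C_1$ independent of $\eps$ and $k$.

The functions $\xi_k$ are monotone. Thus every sequence of indices has a subsequence along which $t_k\to t_\infty$ and $\xi_k\to\xi_\infty$ pointwise on $[0,t_\infty)$. Fix $t<\min\{t_\infty,T\}$. By Fact 1, $u_+-u_-$ converges weakly to $g$ on compact subintervals of $[\ell,\xi_\infty(t))$. It is also bounded by $2\pi$. By Fact 1 and \eqref{DV}, the time integral of $\vp_--\vp_+$ along the leaf $\ell$ tends to zero. Integrating Lemma \ref{formulas}(d) and passing to the limit, we find
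\[
\int_\ell^{\xi_\infty(t)}g\,dz=\int_\ell^{\xi(0)}g\,d\zeta-\pi t+\int_0^t\!\int_\ell^{\xi_\infty(t')}\beta'g\,dz\,dt'.
\]
By \eqref{ode}, $\xi$ satisfies the same equation. Since $g>0$, Gronwall's lemma gives $\xi_\infty=\xi$. Consequently,
\begin{equation}\label{Alim}
A_k(\zeta,t)\to\int_\zeta^{\xi(t)}g\,dz\qquad\text{for }\ell\le\zeta\le e_*,
\end{equation}
for these times $t$, and trivially for $t=0$.

For $\zeta=e-r/4$ the limit is at least a constant $a_0>0$, which is independent of $\eps$ because $\xi>e-r/8$. Choose $t_0<a_0/(2C_1)$. By \eqref{lip}, for large $k$ the area $A_k(e-r/4,t)$ has a positive lower bound on $[0,t_k)$. Hence $\xi_k$ stays above $e-r/4$ by a definite amount. By Lemma \ref{fold}, the flow is smooth at $t_k$, with non-degenerate folds. This forces $t_k=T+t_0$, and the assertions follow.\hfill$\circledast$

{\bf Fact 3:} {\em For large $k$ we have $e-\eps<\xi_k(T)<e$, and at time $T$
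\[
\Big|\int_J(u-\bar u)\,dz\Big|\le C\eps
\]
for every interval $J$ in the domain of $u(\cdot,T)$, with $C$ independent of $\eps$. If the branch meets the axis, we only consider intervals contained in $\{z\ge\eps\}$.}

{\em Proof:} By Fact 2 and monotonicity, $\limsup\xi_k(T)\le e_*<e$. The lower bound follows from \eqref{lip} and \eqref{Alim} with $\zeta=e-\eps$.

Let $h>0$ be small. Since $\xi$ is strictly decreasing, there is a fixed $\zeta_1$ with $\limsup\xi_k(T)<\zeta_1<\lim\xi_k(T-h)$. We apply Fact 1 up to time $T-h$, on an interval ending at $\zeta_1$, and then \eqref{DV} on $[T-h,T]$. This gives $|V(\cdot,T)|\le o(1)+Ch$ all the way to the folds. Hence $V(\cdot,T)\to0$ uniformly. Finally, $p(\cdot,T)=u^0$ differs from $\bar u$ only within $\eps$ of the folds, and there by at most $2\pi$.\hfill$\circledast$

\subsection{The flow after time \texorpdfstring{$T$}{T}}
Choose $\eps_j\to0$, and then $k_j$ so large that Facts 2 and 3 hold and the initial area exceeds $j$. We translate time so that $T$ becomes $0$, keeping the labels $\zeta$. We obtain smooth flows $\Gamma^j_t$, $t\in[0,t_0]$, that satisfy \eqref{good}. At $t=0$ their folds tend to $e$, and their primitives tend to those of $\Gamma$. Let $\Gamma_t$ be the flow of $\Gamma$. We will show that $\Gamma^j_t\to\Gamma_t$ smoothly for small $t>0$. In what follows we pass to subsequences, and we decrease a time $t_1\in(0,t_0]$, whenever necessary.

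{\bf Fact 4:} {\em Outside the arcs $\{\zeta>e-r\}$, the branches $u^j$ converge smoothly for $t\in(0,t_1]$ to solutions $u^\infty$. These are smooth up to $t=0$, with initial value $\bar u$. The statement includes the points on the axis.}

{\em Proof:} Away from the axis this is Lemma \ref{delay}(b). Near the axis, fix a small $z_1>0$ and let $\delta\in(0,z_1/4)$. By Lemma \ref{delay}(a), for small $h$ and large $j$ we have $|\vp^j|\le\vp_1$ on $\{\delta\le z\le z_1\}$ at time $h$. The constant $\vp_1$ does not depend on $\delta$ or $h$. Put
\[
y=z^2+2(n-1)(t-h)\qquad\text{or}\qquad y=e^{-2n(t-h)}z^2+\frac{n-1}{n}\big(1-e^{-2n(t-h)}\big)
\]
in the Euclidean and in the spherical case, respectively. Then $Dy=0$, and $y=z^2$ at time $h$.

Let $\chi$ be a cut-off function of $y$ which vanishes outside $[\delta^2,z_1^2]$ and equals $1$ on $[2\delta^2,z_1^2/2]$. We apply Lemma \ref{grad}, with $K=C\delta^{-2}$, during a time $C\delta^2$. At the end of that time $y\ge2\delta^2$ everywhere. Hence $\cos\vp^j\ge c>0$ on a fixed neighbourhood of the axis, with $c$ independent of $\delta$ and $h$. A second application of Lemma \ref{grad}, with a fixed cut-off function, keeps such a bound up to time $t_1$.

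Now let $\delta,h\to0$. Near the axis, $u^j$ converges smoothly for $t>0$ to a solution with bounded gradient. This solution attains the smooth initial value $\bar u$ away from the axis, hence uniformly. By parabolic regularity it is smooth up to $t=0$.\hfill$\circledast$

We now fix a fold of $\Gamma$, and we assume without loss of generality that $\theta=0$ there. By (ii), the arc of $\Gamma$ above the leaf $\ell$ is a graph over $\theta$. Let $\hat\Gamma_t$ be its evolution with endpoints $\theta=u^\infty_\pm(\ell,t)$ on that leaf. By Fact 4, these Dirichlet data are smooth and compatible to all orders. Hence $\hat\Gamma_t$ is smooth on $[0,t_1]$. It has one non-degenerate fold and two branches $\hat u_-<\hat u_+$.

{\bf Fact 5:} {\em The primitives of $u^j_\pm$ converge uniformly to those of $\hat u_\pm$. Below the fold of $\hat\Gamma_t$, and for $t>0$, we have $u^j_\pm\to\hat u_\pm$ locally smoothly.}

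{\em Proof:} We first extend the branches of both flows to $[\ell,e]\times[0,t_1]$. Call a point {\em passed}, for one of the flows, if it lies at or above its fold. At a passed point $(\zeta,t)$, we let both $u_\pm$ be the value of $\theta$ at which the fold crossed the leaf $\zeta$, or $0$ if that leaf was above the fold at time $0$. We also set $\vp_-=\pi/2$ and $\vp_+=-\pi/2$ there.

The extended angles are continuous. The law \eqref{law} still holds, because the terms produced by the moving fold on its two sides cancel. Take primitives on $[\ell,e]\times[0,t_1]$ that vanish at $(\ell,0)$, and put $V_\pm=U^j_\pm-\hat U_\pm$. By Fact 3, $V_\pm(\cdot,0)\to0$ uniformly. Define
\[
\mu(t)=V_-(e,t)-V_+(e,t),\qquad W_-=V_--\mu,\qquad W_+=V_+.
\]
The leaf $e$ is passed for both flows, so $|\mu'|\le C\max|V_\pm|$ by \eqref{prim}. Moreover,
\begin{equation}\label{WA}
W_--W_+=A^j-\hat A.
\end{equation}
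Here each area is zero at the passed points of its flow and, by \eqref{good}, positive at the other points.

By Fact 4, there are positive numbers $h_j,\eta_j\to0$ such that $|u^j_\pm-\hat u_\pm|<\eta_j$ on $\{\ell\}\times[h_j,t_1]$. For $t\ge h_j$, let $E(t)$ be the maximum of
\[
\pm W_i+\eta_j\big(z-Z(\ell,t)\big)
\]
over $\zeta\in[\ell,e]$, both indices $i\in\{-,+\}$, and both signs. It is not attained at $\zeta=\ell$. Suppose that it is attained with the plus sign. We claim that $\vp^j_i\le\hat\vp_i$ at the maximum point.
\begin{enumerate}
\item[--] If the point is passed for neither flow, this follows from $(W_i)_{zz}\le0$.
\item[--] If it is passed for both flows, the two angles are equal.
\item[--] If it is passed only for $\Gamma^j$, then $W_-<W_+$ by \eqref{WA}. So $i=+$, and $\vp^j_+=-\pi/2$.
\item[--] If it is passed only for $\hat\Gamma$, then $W_->W_+$. So $i=-$, and $\hat\vp_-=\pi/2$.
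\end{enumerate}
For the minus sign, the roles of the two flows are exchanged. By \eqref{prim}, it follows that almost everywhere
\[
(E+|\mu|)'\le C(E+|\mu|+\eta_j).
\]
Primitives move with bounded speed, so $E+|\mu|$ tends to zero at time $h_j$. Hence $V_\pm\to0$ uniformly on $[\ell,e]\times[0,t_1]$.

In particular $A^j\to\hat A$. Thus, for large $j$, a rectangle lying below the fold of $\hat\Gamma$ also lies below that of $\Gamma^j$. Lemma \ref{delay}(b) gives smooth convergence there. The limits have the primitives $\hat U_\pm$, so they are $\hat u_\pm$.\hfill$\circledast$

{\bf Fact 6:} {\em For every small $t>0$, the arc of $\Gamma^j_t$ above the leaf $\ell$ converges smoothly to $\hat\Gamma_t$.}

{\em Proof:} Choose $K$ so that the fold of $\hat\Gamma_t$ lies above $e-Kt/4$ for $t>0$. Let $h>0$ be small. The constants below do not depend on $h$, and $j$ is large depending on $h$.

Since the fold of $\hat\Gamma$ is non-degenerate, on $[e-Kh,e]\times[0,3h]$ the extended functions satisfy
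\begin{equation}\label{near}
|\hat u_-|+|\pi/2-\hat\vp_-|\le C\sqrt h.
\end{equation}
Let $\Omega$ be the set where $h\le t\le3h$ and $\zeta$ lies between $e-Kh$ and the fold of $\Gamma^j_t$. On $\Omega$, put
\[
x=\pi/2-\vp^j_-\in[0,\pi),\qquad Q=U^j_--\hat U_-(e,t).
\]
By \eqref{near} and Fact 5, both $Q$ and $\cK U^j_--\cK\hat U_-(e,t)$ are $O(h^{3/2})$. With the operator $\cL$ of $u^j_-$, Lemma \ref{formulas} gives $|\cL x|\le C$ and
\[
\cL Q=-(x+\sin x\cos x)+O(h^{3/2})\le-x/2+Ch^{3/2}.
\]
Consider a maximum point in $\Omega$ of
\[
\Phi=(t-h)x+4Q.
\]
If it lies at the fold, or at time $h$, then $(t-h)x=0$. If it lies on $\zeta=e-Kh$, then $x\le C\sqrt h$ by \eqref{near} and Fact 5. Otherwise $0\le\cL\Phi\le-x+Ch$. In all cases $\Phi\le Ch^{3/2}$. Therefore
\[
x\le C\sqrt h\qquad\text{for }2h\le t\le3h.
\]
The same estimate holds for $\pi/2+\vp^j_+$, by the symmetry $\theta\mapsto-\theta$.

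For $2h\le t\le3h$, the arc of $\Gamma^j_t$ above $e-Kh$ is thus a graph over $\theta$ with bounded slope. Near its endpoints it converges smoothly, by Fact 5. Interior estimates then bound all its derivatives at time $3h$. Every limit graph coincides with $\hat\Gamma_{3h}$ away from the fold, hence everywhere.\hfill$\circledast$

{\bf Proof of Proposition \ref{step}.}
By Facts 4 and 6, for small $t>0$ the profiles $\Gamma^j_t$ converge smoothly. The limit is made of the graphs $u^\infty$ and the arcs $\hat\Gamma_t$, which agree where they overlap. It is therefore a solution that is smooth up to $t=0$, with initial value $\Gamma$. By uniqueness, it is $\Gamma_t$. Since $\Gamma_t\to\Gamma$ as $t\to0$, a diagonal argument gives the profiles $\Gamma'_j$ and the times $T_j$. The assertions on the area and on simple profiles were checked in Section \ref{initial}.

It remains to consider bisecting curves of $\S^2$, where $Z=e^t\zeta$. Orient the curve, and let $2\pi\iota$ be the total turning of its tangent with respect to the frame $(\partial_z,\partial_\theta)$. Then
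\[
\int\kappa\,ds=2\pi\iota-\oint z\,d\theta.
\]
Each fold contributes $\pm\pi$ to $2\pi\iota$, and $\iota$ is the same for $\Gamma$ and $\Gamma^{\eps,k}$. The shear does not change $\oint\zeta\,d\theta$. By the choice of $e_*$ and \eqref{ode}, each reservoir changes it by
\[
\pm\int_{e_*}^{\xi(0)}g\,d\zeta=\pm\pi(1-e^{-T}),
\]
with the sign of its fold. Consequently,
\[
\int_{\Gamma^{\eps,k}}\kappa\,ds=2\pi\iota-e^{-T}\oint_\Gamma z\,d\theta-2\pi\iota(1-e^{-T})=e^{-T}\int_\Gamma\kappa\,ds.
\]
By the Gauss--Bonnet theorem, an embedded curve bisects the area exactly when $\int\kappa\,ds=0$. This completes the proof.\qed

\section{Density theorems}

In this section we iterate Proposition \ref{step}, by the classical Mittag-Leffler argument.

\subsection{Proof of Theorem \ref{THMA}}
A smooth flow on a compact time interval depends continuously on its initial immersion in the $C^\infty$ topology. After a small perturbation, we may therefore assume that the profile of $f_0$ avoids $\{w=0\}$ and that $z$ is a Morse function on it. Choose $(b_-,b_+)$ and $T$ so that this profile belongs to $\cC$.

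We construct inductively times $0=\tau_0<\tau_1<\cdots$, with $T\le\tau_{i+1}-\tau_i\le2T$, and smooth solutions $F^i$ on $[-\tau_i,\tau]$ whose initial profiles belong to $\cC$. Put $F^0=f$. Given $F^i$ and a number $\delta_i>0$, apply Proposition \ref{step} to the initial profile of $F^i$. After a reparametrization, continuous dependence gives a solution $F^{i+1}$ such that
\[
\|F^{i+1}-F^i\|_{C^{i+1}(M\times[-\tau_i,\tau])}<\delta_i,\qquad
\operatorname{Area}\big(F^{i+1}_{-\tau_{i+1}}\big)>\max_{[-i-2,\,-1]}\Lambda.
\]
We choose $\delta_i\le\delta_{i-1}/2$. We also take it so small that every map within $2\delta_i$ of $F^i$ in $C^1(M\times[-\tau_i,\tau])$ is a family of immersions and, if $i\ge1$, satisfies the area inequality required of $F^i$.

Since $\tau_i\to\infty$, the sequence $F^i$ converges in $C^\infty_{\rm loc}(M\times(-\infty,\tau])$ to a smooth ancient solution $F$. The first steps can be made small in any prescribed $C^l$ norm, so $F$ can be taken arbitrarily close to $f$. This proves (a).

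If $t\le-1$, then $t\in[-\tau_{i+1},-\tau_i]$ for some $i\ge1$, and $t\ge-i-1$ because $2T\le1$. The area is non-increasing along the flow, so
\[
\operatorname{Area}(F_t)\ge\operatorname{Area}(F_{-\tau_i})\ge\Lambda(t).
\]
This proves (b).\qed

\subsection{Proof of Theorem \ref{THMB}}
By continuous dependence, we may assume that $f_0$ is simple. By Proposition \ref{step}, the initial profiles of all the solutions $F^i$ can then be chosen simple. The flow preserves embeddedness, so each $F^i$ is embedded on $[-\tau_i,\tau]$. Embeddings form a $C^1$-open set. It suffices to choose $\delta_i$ so small that every map within $2\delta_i$ of $F^i$ is a family of embeddings.\qed

\subsection{Proof of Theorem \ref{THMC}}
After a small rotation of the height function, we may assume that the given curve avoids the poles. We carry out the previous construction with bisecting curves, as Proposition \ref{step} allows. The area $a$ enclosed by an embedded solution in $\S^2$ satisfies $a'=a-2\pi$. Hence all the slices of $F^i$, and so of $F$, bisect the area. In particular, $F$ cannot shrink to a point. By the theorems of Grayson \cite{grayson} and Gage \cite{gage}, it exists for all positive times and converges smoothly to a great circle. Its length is at least $\Lambda(t)$ for $t\le-1$.

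The Hopf fibration is a Riemannian submersion from $\S^3$ onto the sphere of radius $1/2$, and its fibres are geodesics of length $2\pi$. Thus the mean curvature vector of a Hopf torus is the horizontal lift of the curvature vector of its base curve. Areas and volumes in $\S^3$ are $2\pi$ times the corresponding lengths and areas in the base, and great circles lift to Clifford tori. After a parabolic rescaling, the solutions above therefore lift to embedded eternal solutions in $\S^3$ with the stated properties. The density assertion follows from Remark \ref{rem}.\qed

\end{document}
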